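\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[text={160mm,240mm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\O{\mathscr{O}}
\def\X{\mathscr{X}}
\def\A{\mathscr{A}}
\def\kk{\Bbbk}
\def\ep{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}

\title[Sharp degree bounds for the log cotangent bundle]{Sharp degree bounds for the positivity of the logarithmic cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a smooth projective variety of dimension $n$, the logarithmic cotangent bundle along $n$ general hypersurfaces of degrees greater than $12n^2$ is almost ample. The previous bound was $(4n)^{n+2}$. For $c$ hypersurfaces with $n\leqslant c\leqslant 2n$, we find the order of magnitude of the best possible bound. When $c-n=o(n)$, we show that it is asymptotic to $4n^2/j_{c-n}^2$, where $j_k$ is the first positive zero of the Bessel function $J_k$.
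\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth complex projective variety of dimension $n\geqslant 2$, and let $D=\sum_{i=1}^cD_i$ be a simple normal crossing divisor. Along $D_I:=\bigcap_{i\in I}D_i$, the residues define a trivial quotient of $\Omega_Y(\log D)$, and hence a subvariety $\tilde D_I\cong D_I\times\P^{\#I-1}$ of $Y_1(D):=\P(\Omega_Y(\log D))$. These subvarieties prevent $\Omega_Y(\log D)$ from being ample. Following Brotbek and Deng \cite{BD}, one calls it \emph{almost ample} if they are the only obstruction, that is, if $\O_{Y_1(D)}(1)$ is big and its augmented base locus is
\[
\mathbf B_+\big(\O_{Y_1(D)}(1)\big)=\bigcup_{0<\#I<n}\tilde D_I .
\]
They proved that this holds for $c\geqslant n$ general members of $|L^m|$, where $L$ is very ample and $m\geqslant(4n)^{n+2}$. They also showed that it fails on $\P^n$ when $c<n$.

In this paper we ask how large the degrees must be. Our first result is explicit.

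\begin{thmx}\label{A}
Let $Y$ be a smooth projective variety of dimension $n\geqslant2$, let $L$ be very ample, and let $c\geqslant n$. Let $m_1,\dots,m_c\geqslant2$ be integers such that
\begin{equation}\label{eq:harmonic}
\sum_{i=1}^c\frac1{m_i-1}\leqslant\frac{(c-n+2)^2}{12(3n+c)} .
\end{equation}
If $D_i\in|L^{m_i}|$ are general and $D=\sum D_i$, then $\Omega_Y(\log D)$ is almost ample and $\O_{Y_1(D)}(1)$ is semiample.
\end{thmx}

For $c=n$ it is thus enough that all degrees exceed $12n^2$. For $c=2n$ it is enough that they exceed $120$, in every dimension. The arithmetic condition imposed on unequal degrees in \cite{BD} is not needed.

Let $m(n,c)$ be the least integer $m\geqslant2$ such that almost ampleness holds for every $(Y,L)$ of dimension $n$, all $m_1,\dots,m_c\geqslant m$, and general $D_i\in|L^{m_i}|$. Let $j_k$ be the first positive zero of $J_k$.

\begin{thmx}\label{B}
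There is an absolute constant $A$ such that, for $2\leqslant n\leqslant c\leqslant2n$,
\[
\frac{4n(n+1)}{j_{c-n}^2}-2\ \leqslant\ m(n,c)\ \leqslant\ \left\lceil\left(1+A\sqrt{\frac{c-n+1}{n}}\,\right)\frac{4n^2}{j_{c-n}^2}\right\rceil .
\]
The lower bound is already forced by $(Y,L)=(\P^n,\O(1))$.
\end{thmx}

So $m(n,c)$ has order $n^2/(c-n+1)^2$ throughout this range, and $m(n,c)\sim4n^2/j_{c-n}^2$ whenever $c-n=o(n)$. For the smallest possible number of components,
\[
m(n,n)=\frac4{j_0^2}\,n^2+O(n^{3/2}),\qquad \frac4{j_0^2}=0.6916\ldots
\]
We do not determine the exact value of $m(n,c)$. Proposition \ref{prop:lower} gives a necessary condition in terms of a Jacobi polynomial, and we do not know whether its strict form is always sufficient.

\medskip
The other results on almost ampleness that we know of concern hyperplanes in $\P^n$. After Noguchi's example of six lines \cite{Nog} and its extension by Darondeau and Rousseau \cite{DR}, D\'erand \cite{Der} proved that $c$ general hyperplanes have this property exactly when $c\geqslant4n-2$. The compact analogue of our problem is Debarre's conjecture on complete intersections. It was proved by Brotbek--Darondeau \cite{BDa} and Xie \cite{Xie}. In that setting, Coskun and Riedl \cite{CR} obtained degree bounds quadratic in the dimension $n$ when the codimension is at least $2n-2$.

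\medskip
The proof uses neither Fermat type equations nor a resolution of the $\tilde D_I$. We reduce the theorems to a lower bound for the degree of $\O_{Y_1(D)}(1)$ on certain curves, and then use three ingredients.

The first turns sections into bounds on curves. We let the equations vary in linear systems of small dimension, just large enough for the deformations of the curve to cover all that they can. A section on the total space of this family, of small degree in the parameters, cannot vanish to high order along the curve, and we differentiate it. Differentiation in a universal family goes back to Clemens, Ein, Voisin and Siu \cite{Cle,Ein,Voi,Siu}; see also \cite{EKL}. Enlarging a family until a special locus becomes dense is the idea behind the technique of Riedl and Yang \cite{RY} used in \cite{CR}.

The second ingredient produces the section. The algebraic Morse inequality \cite[Theorem 2.2.15]{Laz} is too weak for our purpose. We replace it with a bigness criterion for irreducible complete intersections, Theorem \ref{thm:big}, which uses exact intersection numbers. Here these numbers are controlled by Laguerre polynomials, which accounts for the Bessel zeros. This is enough for Theorem \ref{A}.

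Differentiation loses a constant factor, and the third ingredient removes this loss. The loss is governed by the most negative quotient of $\Omega_{\P^N}(1)$ along the curve, where $Y\subset\P^N$. We record this quotient by lifting the curve to a flag variety, and we compensate for it in the line bundle whose sections we construct.

\medskip
Section \ref{se:curves} contains the reduction to curves and the statements of the first two ingredients. The upper bounds are proved in Section \ref{se:main}, and the lower bound in Section \ref{se:optimal}. The two ingredients do not involve logarithmic geometry and are proved in Section \ref{se:tools}.

\section{Curves in the projectivized logarithmic cotangent bundle}\label{se:curves}

\subsection{Conventions}
Varieties are complex and irreducible, and $\P(E)$ parametrizes rank one quotients. We write line bundles additively when convenient. For an inhomogeneous class, $\int_Z$ is the degree on $Z$ of its part of degree $\dim Z$. A point of a variety defined over a countable field $\kk\subset\C$ is \emph{generic over $\kk$} if it lies in no proper closed subset defined over $\kk$.

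A \emph{curve} in a variety is a non-constant morphism from a smooth connected projective curve $C$. For a vector bundle $E$ on $C$, let $\mu(E)$ be its smallest Harder--Narasimhan slope. It is the infimum of $\deg Q/\deg\varphi$ over finite covers $\varphi$ of $C$ and invertible quotients $Q$ of $\varphi^*E$. It does not decrease under quotients, the slope of an extension is at least the minimum of the two slopes, and $\mu(\Sym^qE)=q\mu(E)$; see \cite[\S6.4]{Laz}. If a vector space $W$ generates a line bundle $G$, the kernel of evaluation is a quotient of $\Lambda^2W\otimes G^{-1}$. Hence
\begin{equation}\label{eq:koszul}
\mu\big(\ker(W\otimes\O_C\to G)\big)\geqslant-\deg G .
\end{equation}

If a connected solvable linear group acts on a projective variety, every effective cycle is rationally equivalent to an invariant effective cycle \cite{Hir}. Thus a subvariety of $S\times\prod\P^{\rho_i}$ is equivalent to a sum of cycles $Z\times\prod\P^{\rho_i'}$ with $Z\subset S$. Likewise, a subvariety of a product of flag varieties is equivalent to a sum of products of Schubert varieties. We integrate out projective factors with the formula
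\begin{equation}\label{eq:integrate}
\int_{\P^r}e^{s\eta}(\eta+G)=\frac{s^r}{r!}\Big(\frac rs+G\Big)\qquad(s>0),
\end{equation}
where $\eta$ is the hyperplane class and $G$ comes from the other factors.

\subsection{Logarithmic vector fields as differential operators}\label{sse:operators}
Let $\A$ be the bundle of differential operators of order at most one on $L$. It has rank $n+1$. In a local frame of $L$, an operator has the form $\partial=\delta+\varphi$, with $\delta$ a vector field and $\varphi$ a function. It acts on $L^m$ as $\delta+m\varphi$.

Let $D_i=(f_i=0)$ with $f_i\in H^0(Y,L^{m_i})$, and suppose that $D$ has simple normal crossings. Then
\begin{equation}\label{eq:logtangent}
T_Y(-\log D)\cong\big\{(\partial,\lambda_1,\dots,\lambda_c)\in\A\oplus\O_Y^{c}\ \big|\ \lambda_1=0,\ (\partial-\lambda_i)f_i=0\ \text{for all }i\big\}.
\end{equation}
Indeed, the equations say that $\delta$ is logarithmic, that $\varphi=-\delta f_1/(m_1f_1)$, and that $\lambda_i=\varphi+\delta f_i/(m_if_i)$. A logarithmic tangent vector is determined by its image in $T_Y$ and the values of the $df_i/f_i$ on it. So \eqref{eq:logtangent} is a subbundle.

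Write $\zeta=\O_{Y_1(D)}(1)$, and write $h$ for any pull-back of $L$. On $Y_1(D)$, the $\lambda_i$ become sections of $\zeta$ and $\partial$ becomes a section of $\A\otimes\zeta$. They have no common zero. The union of all the $\tilde D_I$ is the locus where the symbol of $\partial$ vanishes in $T_Y$.

\subsection{A criterion for almost ampleness}

\begin{dfn}
A curve $C\to Y_1(D)$ is \emph{admissible} if none of the $\partial-\lambda_i$ vanishes identically on $C$, and $\lambda_i|_C=a_iw$ for some $w\in H^0(C,\zeta)$ and constants $a_i$.
\end{dfn}

\begin{prop}\label{prop:criterion}
Suppose that, for some $\ep>0$, every admissible curve satisfies $\zeta\cdot C\geqslant\ep\,h\cdot C$. Then $\zeta$ is semiample and $\Omega_Y(\log D)$ is almost ample.
\end{prop}

\begin{proof}
Every curve in $\Sigma:=(\lambda_1=\dots=\lambda_c=0)$ is admissible, so $\zeta-\ep h$ is nef on $\Sigma$. Since $\zeta+sh$ is ample for large $s$, it follows that $\zeta|_\Sigma$ is ample. The base locus of $\zeta$ lies in $\Sigma$, and a line bundle which is ample on its base locus is semiample, by the Zariski--Fujita theorem \cite{Fuj}, \cite[Remark 2.1.32]{Laz}. Hence $\zeta$ is semiample, and $\mathbf B_+(\zeta)$ is the union of the curves $C$ with $\zeta\cdot C=0$.

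Such a curve has $h\cdot C>0$, so it is not admissible. In particular it is not contained in $\Sigma$. Thus $\zeta|_C$ has a non-zero section and is trivial, and the $\lambda_i$ are constant on $C$. The only remaining possibility is that $\partial=\lambda_i$ on $C$ for some $i$. Then $C$ lies in some $\tilde D_I$, and $\#I<n$ because $h\cdot C>0$. Conversely, these $\tilde D_I$ are covered by curves of degree zero. Finally, $\zeta$ is big because $\mathbf B_+(\zeta)$ is a proper subset.
\end{proof}

\subsection{Families of complete intersections}\label{sse:families}
Let $S$ be a projective variety. For $1\leqslant i\leqslant c$, let $W_i$ be a finite dimensional vector space, and let $W_i\otimes\O_S\to G_i$ be a surjection onto a line bundle, with kernel $K_i$. Let $P_i$ be a linear subspace of dimension $\rho_i\geqslant1$ in the space $P(W_i)$ of lines of $W_i$, and let $\eta_i$ be its hyperplane class. Put $P=\prod P_i$ and
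\[
\X_P:=\{(z,[g_1],\dots,[g_c])\in S\times P\mid g_1(z)=\dots=g_c(z)=0\},
\]
with its reduced structure. It is cut out by sections of the $G_i+\eta_i$.

For general $P$, the set $\X_P$ is irreducible of codimension $c$. Indeed, it is a bundle with fibre $\prod\P^{\rho_i-1}$ away from the base loci of the $P_i$. The base loci with indices in $I\neq\varnothing$ meet in codimension at least $2\#I$, while the fibre dimension jumps by only $\#I$. So no component lies over them.

The next two statements are proved in Section \ref{se:tools}.

\begin{prop}\label{prop:diff}
Let the above data and a $\Q$-line bundle $\alpha$ on $S$ be defined over a countable algebraically closed field $\kk$. Let $f\in\bigoplus W_i$ be generic over $\kk$. Let $C\to S$ be a curve on which all the $f_i$ vanish, and which lies in no proper closed subset defined over $\kk$. Let $\kappa_i\in\Q_{>0}$.

Suppose that a positive multiple of $\alpha+\sum\kappa_i\eta_i$ has a non-zero section on $\X_P$ whenever $P$ is generic over $\kk$, all $\rho_i\geqslant1$, and $\sum\rho_i<\dim S$. Then
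\[
\alpha\cdot C\geqslant\Big(\sum_i\kappa_i\Big)\min_i\mu(K_i|_C).
\]
\end{prop}

\begin{dfn}
We say that $(\alpha;G_1,\dots,G_c)$ has property $(\ast)$ on $S$ if there is $\ep>0$ such that
\[
\int_Ze^{\alpha}\prod_{i=1}^c(G_i+y_i)\geqslant0
\]
for all subvarieties $Z\subset S$ and all real numbers $y_i\in[0,\ep]$.
\end{dfn}

\begin{thm}\label{thm:big}
Let $\pi:S\to\P^N$ be a morphism from a projective variety, and put $h=\pi^*\O(1)$. Let $\alpha$ be a $\pi$-ample $\Q$-line bundle, and let $G_1,\dots,G_c$ be globally generated line bundles. Suppose that $(\ast)$ holds. If $X\subset S$ is the common zero locus of sections $g_i$ of $G_i$, and $X$ is irreducible of codimension $c$, then $(\alpha+sh)|_X$ is big for every rational $s>0$.
\end{thm}

\section{Proof of the main results}\label{se:main}

\subsection{The main technical result}
Put $k=c-n$ and $d_i=m_i-1$. Choose $V\subset H^0(Y,L)$ defining an embedding $Y\subset\P^N=\P(V)$ with $N\leqslant2n+1$. Let $\kk$ be a countable algebraically closed field over which $(Y,L,V)$ is defined. Let $f=(f_i)\in\bigoplus H^0(Y,L^{m_i})$ be generic over $\kk$, and let $D$ be the corresponding divisor.

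\begin{thm}\label{thm:technical}
There is an absolute constant $A$ with the following property. Suppose that either
\begin{enumerate}
\item[(a)] inequality \eqref{eq:harmonic} holds, or
\item[(b)] $c\leqslant2n$ and $m_i\geqslant\big(1+A\sqrt{(k+1)/n}\big)\,4n^2/j_k^2$ for all $i$.
\end{enumerate}
Then there is $\ep>0$ such that $\zeta\cdot C\geqslant\ep\,h\cdot C$ for every admissible curve in $Y_1(D)$.
\end{thm}

\begin{proof}[Theorem \ref{thm:technical} $\Rightarrow$ Theorem \ref{A} and the upper bound in Theorem \ref{B}]
Proposition \ref{prop:criterion} gives the conclusions for generic $f$. They are witnessed by finitely many sections: some generate a multiple of $\zeta$, and the others cut out $\bigcup_{\#I<n}\tilde D_I$ in a bundle of the form $\nu\zeta-(\text{ample})$. These sections extend over a Zariski open set of parameters. After shrinking this set, they acquire no further base points. The inclusion $\tilde D_I\subset\mathbf B_+(\zeta)$ for $\#I<n$ always holds.
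\end{proof}

\subsection{Setting}\label{sse:setting}
Let $x$ be the tautological section of $V^\vee\otimes L$, and put $M=\ker(V\otimes\O_{\P^N}\to\O(1))$. The map $[\partial]\mapsto[\partial x]$ embeds $\P(\A^\vee)$ in $Y\times\P^N$. Let $\omega$ be the hyperplane class of the second factor. On $\P(\A^\vee)$, the map $g\mapsto\partial g$ is a surjection from $H^0(Y,L^m)\otimes\O$ onto the line bundle $\omega+(m-1)h$.

\begin{lem}\label{lem:slope}
Let $m\geqslant2$, and let $K$ be the kernel of this surjection. For every curve $C$ in $\P(\A^\vee)$,
\[
\mu(K|_C)\geqslant\min\big\{2\mu(M|_C),\ ((m-1)h-\omega)\cdot C\big\}.
\]
\end{lem}

\begin{proof}
The space $\Sym^mV$ already generates $\omega+(m-1)h$. Let $K'$ be the corresponding kernel. Then $K$ is an extension of a trivial bundle by a quotient of $K'$. Since $\mu(M|_C)\leqslant0$, it suffices to treat $K'$. The forms which are singular at $x$ make up a subbundle $K''\subset K'$, and $K''$ is a quotient of $\Sym^2M\otimes\Sym^{m-2}V$. Taking the differential at $x$ identifies $K'/K''$ with $\ker(V\otimes\O\to\omega)\otimes L^{m-1}$. Now apply \eqref{eq:koszul}.
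\end{proof}

Fix an admissible curve $C$. To prove Theorem \ref{thm:technical}, we may assume that $h\cdot C>0$ and $\zeta\cdot C\leqslant h\cdot C$. Normalize $a=(a_i)$ so that either $a=0$ and $w=0$, or $a_1=0$ and some $a_i=1$. Then $\kk(a)$ has transcendence degree at most $c-2$ over $\kk$. With $v=\partial x$, we have morphisms
\[
v_0=[v:wx]:C\to\P^{2N+1},\qquad v_i=[v-a_iwx]:C\to\P^N\quad(1\leqslant i\leqslant c).
\]
The corresponding hyperplane classes satisfy
\begin{equation}\label{eq:omega}
\omega_i\cdot C\leqslant(\zeta+h)\cdot C\leqslant2h\cdot C\qquad(0\leqslant i\leqslant c).
\end{equation}
Let $F=\P(M)$ be the variety of pointed lines in $\P^N$, and let $\xi$ be its tautological class. In case (b) we shall choose a lift of $C\to Y$ to $F|_Y$. Regarding $a\in\C^c\subset\P^c$ as a constant map, we then send $C$ to
\[
\P^c\times Y\times(\P^N)^c\quad\text{in case (a)},\qquad
\P^c\times F|_Y\times\P^{2N+1}\times(\P^N)^c\quad\text{in case (b)}.
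\]
Let $S$ be the smallest subvariety defined over $\kk$ which contains the image. Let $S_a$ be its fibre over $a$. Note that $a$ is a generic point of the image of $S$ in $\P^c$.

All the $v_i$ are rational functions over $\kk(a)$ of the point $[\partial:w]$ of $\P(\A^\vee\oplus\O_Y)$, a variety of dimension $2n+1$. Hence \emph{the image of $S_a$ under $x$ and the $v_i$ has dimension at most $2n+1$}. In particular,
\begin{equation}\label{eq:dimS}
\dim S\leqslant2n+c-1\ \text{ in case (a)},\qquad\dim S\leqslant6n\ \text{ in case (b)}.
\end{equation}
For $i\geqslant1$, the pair $(x,v_i)$ maps $S$ to $\P(\A^\vee)$. So $W_i=H^0(Y,L^{m_i})$ generates $G_i:=\omega_i+d_ih$ on $S$. By \eqref{eq:logtangent}, the section of $G_i$ given by $f_i$ vanishes on $C$. We are now in the situation of \S\ref{sse:families}.

\begin{lem}\label{lem:combine}
Let $\alpha$ be a rational combination of $h$, the $\omega_i$ and, in case (b), $\xi$, which is relatively ample on $S_a\to Y$. Let $\kappa_i\in\Q_{>0}$. Suppose that
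\begin{equation}\label{eq:goal}
\int_Ze^\alpha\prod_{i=1}^c(\omega_i+d_ih+y_i)\geqslant0
\end{equation}
for all subvarieties $Z\subset S_a$ and all $y_i\geqslant0$ with $\sum\kappa_iy_i\leqslant\dim S-\frac12$. Then
\[
\alpha\cdot C\geqslant\Big(\sum_i\kappa_i\Big)\min_i\mu(K_i|_C).
\]
\end{lem}

\begin{proof}
Let $P$ be generic over $\kk(a)$, with $\rho_i\geqslant1$ and $\sum\rho_i<\dim S$. Let $S'$ be a component of $S_a$. By \eqref{eq:integrate}, integration over $\prod\P^{\rho_i'}$ replaces $\eta_i$ by $\rho_i'/\kappa_i$, up to a positive factor. Hence $(\alpha+\sum\kappa_i\eta_i;\,G_i+\eta_i)$ has property $(\ast)$ on $S'\times P$.

Let $s>0$ be rational. By Theorem \ref{thm:big}, the class $\alpha+sh+\sum\kappa_i\eta_i$ is big on each component of the fibre of $\X_P$ over $a$. This is a geometric generic fibre of $\X_P$ over its image in $\P^c$. So after adding a large multiple of $\O_{\P^c}(1)$, some multiple of the class has a non-zero section on $\X_P$. By conjugation over $\kk$, the same holds for every $P$ of these dimensions which is generic over $\kk$. There are finitely many choices of the $\rho_i$, and $\O_{\P^c}(1)$ has degree zero on $C$. Apply Proposition \ref{prop:diff} and let $s\to0$.
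\end{proof}

\subsection{Intersection numbers and Laguerre polynomials}
We use two facts about special functions.

First, the smallest zero of the Laguerre polynomial $L_r^{(p)}$ exceeds $j_p^2/(4r+2p+2)$, by \cite[Theorem 6.31.3]{Sze}.

Second, $p\mapsto j_p$ is concave for $p\geqslant0$, by \cite{Elb}. Since $j_p>p$, $j_0=2.40\ldots$ and $j_1=3.83\ldots$, it follows for integers $p,i\geqslant0$ that
\begin{equation}\label{eq:bessel}
j_{p+i}\geqslant j_p+i,\qquad p+2\leqslant j_p\leqslant\tfrac32(p+2).
\end{equation}
Put $\Lambda_0=1$ and $\Lambda_p=j_p^2/4$ for $p\geqslant1$. Then $\Lambda_p\geqslant(p+2)^2/4$ for all $p$.

For $u=(u_1,\dots,u_c)$, let $e_l(u)$ be the elementary symmetric functions, and define
\[
\Phi_p(t;u)=\sum_{l\geqslant0}\frac{(-t)^l}{l!}\,e_{p+l}(u),
\qquad\text{so that}\qquad
\int_{\P^b}e^{-th}\prod_{i=1}^c(h+u_i)=\Phi_{c-b}(t;u).
\]

\begin{lem}\label{lem:numerical}
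Let $t>0$, $u_i\geqslant0$, $U=\sum u_i$, $0\leqslant p\leqslant c$ and $b=c-p$.
\begin{enumerate}
\item[(i)] If $tU\leqslant\Lambda_p$, then $\Phi_p\geqslant0$.
\item[(ii)] If $0<\gamma\leqslant1$ and $(1+\gamma)tU\leqslant\Lambda_p$, then for all $l\geqslant1$,
\[
\Phi_{p+l}\leqslant b(b-1)\cdots(b-l+1)\Big(\frac{2U}{\gamma c(p+1)}\Big)^l\,\Phi_p .
\]
\item[(iii)] If $t,U\leqslant2$, then $\Phi_0\geqslant J_0(2\sqrt{tU})-2e^4\sum u_i^2$ and $|\Phi_l|\leqslant e^42^l/l!$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By homogeneity we may take $t=1$. We use a classical argument for symmetric multi-affine functions. Among the minimizers of $\Phi_p$ on the simplex $U\leqslant\Lambda_p$, choose one with the fewest non-zero coordinates. When $u_1+u_2$ and the other coordinates are fixed, $\Phi_p$ is an affine function of $u_1u_2$. If $u_1$ and $u_2$ were distinct and non-zero, this function would be constant, and we could make one of them zero. So the minimizer has $g$ coordinates equal to some $z\leqslant\Lambda_p/g$, and the others vanish.

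The value is clearly non-negative if $g\leqslant p$. Otherwise it equals
\[
z^p\sum_l\binom g{p+l}\frac{(-z)^l}{l!}=z^pL^{(p)}_{g-p}(z).
\]
For $p\geqslant1$, the smallest zero of $L^{(p)}_{g-p}$ exceeds $j_p^2/(4g-2p+2)\geqslant\Lambda_p/g$. For $p=0$ it is at least $1/g$, since the zeros are positive and their reciprocals add up to $g$.

(ii) We may assume that $b\geqslant1$ and $e_p(u)>0$, since otherwise both sides vanish. As a polynomial in $t$,
\[
\Phi_p=\prod_i\Big(u_i-\frac d{dt}\Big)\frac{(-t)^b}{b!}.
\]
By Rolle's theorem it has only real zeros $\tau_1,\tau_2,\ldots$. There are at most $b$ of them, and they are positive because the coefficients alternate. Since $\Phi_p'=-\Phi_{p+1}$, part (i) shows that $\Phi_p$ is non-negative and non-increasing on $[0,\Lambda_p/U]$. Thus $\tau_\nu\geqslant\Lambda_p/U\geqslant(1+\gamma)t$. By Newton's inequalities,
\[
\sum_\nu\frac1{\tau_\nu-t}\leqslant\frac2\gamma\sum_\nu\frac1{\tau_\nu}
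=\frac2\gamma\,\frac{e_{p+1}(u)}{e_p(u)}\leqslant\frac{2bU}{\gamma c(p+1)} .
\]
Now $\Phi_{p+l}/\Phi_p=l!\,e_l\big((\tau_\nu-t)^{-1}\big)$, and Maclaurin's inequality gives the claim.

(iii) Expanding $U^l$ gives $0\leqslant U^l-l!\,e_l(u)\leqslant\binom l2U^{l-2}\sum u_i^2$. Both bounds follow by summation, because $J_0(2\sqrt z)=\sum(-z)^l/l!^2$.
\end{proof}

\subsection{The explicit bound}

\begin{proof}[Proof of Theorem \ref{thm:technical} in case \textup{(a)}]
Put $\Theta=\sum1/d_i$ and $\kappa_i=1/(\Theta d_i)$, so that $\sum\kappa_i=1$. Take
\[
\alpha=\sum_{i=1}^c\kappa_i\omega_i-th,\qquad t=3+\ep,
\]
where $\ep>0$ is rational and small in terms of $n$ and $c$.

We check \eqref{eq:goal}. In $\P^N\times(\P^N)^c$, the class of $Z$ is a sum of classes $\P^b\times\prod\P^{r_i}$ with $b\leqslant n$ and $b+\sum r_i\leqslant2n+1$. By \eqref{eq:integrate}, each of them contributes a positive multiple of $\Phi_{c-b}(t;u)$, where
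\[
u_i=\frac{r_i/\kappa_i+y_i}{d_i}=\Theta(r_i+\kappa_iy_i).
\]
Write $b=n-b'$. By \eqref{eq:dimS}, we have $U\leqslant\Theta(3n+c+b'-\frac12)$. So for small $\ep$,
\[
tU\leqslant3\Theta(3n+c+b')\leqslant\frac{(k+2)^2}4\cdot\frac{3n+c+b'}{3n+c}\leqslant\frac{(k+2+b')^2}4\leqslant\Lambda_{c-b}.
\]
Lemma \ref{lem:numerical}(i) now gives \eqref{eq:goal}.

By Lemma \ref{lem:slope}, \eqref{eq:koszul} and \eqref{eq:omega}, we have $\mu(K_i|_C)\geqslant-2h\cdot C$. Lemma \ref{lem:combine} and \eqref{eq:omega} yield
\[
(\zeta+h-th)\cdot C\geqslant\alpha\cdot C\geqslant-2h\cdot C,
\]
that is, $\zeta\cdot C\geqslant\ep\,h\cdot C$.
\end{proof}

\subsection{The sharp constant}
Fix a flag of linear subspaces in $\P^N$. The Schubert varieties of $F$ are the varieties $F_{b,q}$, for $0\leqslant b\leqslant N$ and $0\leqslant q<N$, defined as follows. The point lies in $\P^b$. If $q\geqslant b$, the line lies in $\P^{q+1}$. If $q<b$, the line lies in $\P^b$ and meets $\P^q$. In both cases $\dim F_{b,q}=b+q$.

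\begin{lem}\label{lem:schubert}
Put $l=\max(1,b-q)$. For $\theta>0$, the push-forward of $e^{\theta\xi}$ under $F_{b,q}\to\P^b$ is
\[
\frac{\theta^q}{q!}\Big(1-\frac{q!\,\theta^l}{(q+l)!}\,h^l\Big).
\]
\end{lem}

\begin{proof}
We must show that $\sum_\nu\xi^\nu$ pushes forward to $1-h^l$. On the variety of all pointed lines of a projective space, it pushes forward to $1-h$, by the Euler sequence. This settles the case $q\geqslant b$.

If $q<b$, then $F_{b,q}$ is the pull-back of a special Schubert variety of codimension $l-1$ from the Grassmannian of lines of $\P^b$. The Chern roots of the rank two quotient bundle are $h$ and $\xi$. So $F_{b,q}$ has class $\sum_{i<l}h^i\xi^{l-1-i}$, and the push-forward is $(1-h)(1+h+\dots+h^{l-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical} in case \textup{(b)}]
We choose absolute constants in the following order: $B\geqslant5$ large, $\gamma_0>0$ small, and $A$ large. The constants implied by $O(\cdot)$ are absolute and independent of these choices. Choose a rational number $\gamma$ with
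\[
B\sqrt{(k+1)/n}\leqslant\gamma\leqslant2B\sqrt{(k+1)/n}.
\]
For $c\leqslant2n$, condition (a) holds as soon as all $d_i\geqslant120n^2/(k+2)^2$. By \eqref{eq:bessel}, if $\gamma>\gamma_0$ and $A$ is large, then (b) implies (a). We may therefore assume that $\gamma\leqslant\gamma_0$. Then $j_k\leqslant2n$ and $d:=\min d_i\geqslant2$.

\smallskip
\emph{Step 1: choice of the class.} After replacing $C$ by a finite cover, we lift it to $F|_Y$ in such a way that
\[
\xi\cdot C\leqslant\mu(M|_C)+\tfrac14\gamma^2\,h\cdot C .
\]
Put $s=(1-\gamma)/c$, $t=1+\gamma$, $\kappa_i=1/(\gamma c)$, and
\[
\beta=\gamma\omega_0+s\sum_{i=1}^c\omega_i,\qquad\alpha=\frac2\gamma\,\xi+\beta-th .
\]
By Lemma \ref{lem:slope} and \eqref{eq:omega}, $\mu(K_i|_C)\geqslant2\mu(M|_C)$. If \eqref{eq:goal} holds, Lemma \ref{lem:combine} therefore gives
\[
\alpha\cdot C\geqslant\frac2\gamma\,\mu(M|_C)\geqslant\frac2\gamma\,\xi\cdot C-\frac\gamma2\,h\cdot C .
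\]
The terms in $\xi$ cancel, and we obtain $(\zeta+h)\cdot C\geqslant\beta\cdot C\geqslant(1+\gamma/2)\,h\cdot C$, as required. It remains to prove \eqref{eq:goal}. By \eqref{eq:dimS}, we may assume that $\sum y_i\leqslant6\gamma nc$.

\smallskip
\emph{Step 2: Schubert decomposition.} Write the class of $Z$ as a sum, with repetitions, of classes $F_{b,q}\times\prod_{i=0}^c\P^{r_i}$. For each class which occurs, the product of nef classes $h^b(\xi+2h)^q\prod\omega_i^{r_i}$ is positive on $Z$. The dimension bound in \S\ref{sse:setting} thus gives
\[
b\leqslant n,\qquad b+\sum_{i=0}^cr_i\leqslant2n+1 .
\]
By \eqref{eq:integrate} and Lemma \ref{lem:schubert}, the contribution of this class to \eqref{eq:goal} is $d_1\cdots d_c\,\varpi\Psi$, where
\[
\varpi=\frac{(2/\gamma)^q}{q!}\,\frac{\gamma^{r_0}}{r_0!}\prod_{i=1}^c\frac{s^{r_i}}{r_i!},
\qquad
\Psi=\Phi_{c-b}(t;u)-\frac{q!\,(2/\gamma)^l}{(q+l)!}\,\Phi_{c-b+l}(t;u).
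\]
Here $l=\max(1,b-q)$ and $u_i=(r_i/s+y_i)/d_i$. Since $(k+1)/n\leqslant\gamma$,
\[
U\leqslant\frac cd\Big(\frac{2n+1-b}{1-\gamma}+6\gamma n\Big)\leqslant(1+O(\gamma))\,\frac{n(2n-b)}d .
\]
By (b), we have $d\geqslant\big(1+\frac{A}{2B}\gamma-O(\gamma)\big)4n^2/j_k^2$. Hence, for $A$ large,
\begin{equation}\label{eq:U}
(1+\gamma)tU\leqslant(1-\gamma)\,\frac{j_k^2}4\Big(1+\frac{n-b}n\Big)\leqslant(1-\gamma)\,\frac{j_{c-b}^2}4 .
\end{equation}
The second inequality uses \eqref{eq:bessel} and $j_k\leqslant2n$. The first also gives $U\leqslant j_k^2/2\leqslant\frac92(k+1)^2$.

Suppose that $(1+\gamma)tU\leqslant\Lambda_{c-b}$. Since $q+l\geqslant b$ and $c-b\geqslant k$, Lemma \ref{lem:numerical}(i) and (ii) give
\begin{equation}\label{eq:Psi}
\Psi\geqslant\Phi_{c-b}\Big(1-\Big(\frac{4U}{\gamma^2c(k+1)}\Big)^l\Big)\geqslant\Phi_{c-b}\Big(1-\frac{18}{B^2}\Big)\geqslant0 .
\end{equation}
By \eqref{eq:U}, this applies whenever $b<c$. This finishes the proof for $c>n$.

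\smallskip
\emph{Step 3: the case $c=n$, when every $\beta-\gamma\omega_i$ is pseudo-effective on $Z$.} Only the terms with $b=n$ remain, and we may assume that there are some. We show that their sum is non-negative. Let $\mathbb E$ denote the average over these terms with weights $\varpi$. For $1\leqslant i\leqslant n$,
\[
\int_Ze^\alpha h^n\omega_i(\beta-\gamma\omega_i)\geqslant0,
\]
because $h^{n+1}=0$ on $Z$, so that $\alpha$ may be replaced here by an ample class $\alpha+s_0h$. In terms of the decomposition, this inequality reads
\[
\frac\gamma{s^2}\,\mathbb E[r_i(r_i-1)]\leqslant\frac1s\,\mathbb E\big[r_i(r_0+\dots+r_n-1)\big]\leqslant\frac ns\,\mathbb E[r_i].
\]
As $ns\leqslant1$, we get $\mathbb E\sum_{i\geqslant1} r_i^2\leqslant2(n+1)/\gamma$. Since $d\geqslant n^2/2$,
\[
\mathbb E\sum u_i^2\leqslant\frac2{s^2d^2}\,\mathbb E\sum_{i\geqslant1} r_i^2+\frac2{d^2}\Big(\sum y_i\Big)^2=O\Big(\frac1{n\gamma}+\gamma^2\Big).
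\]
The function $J_0(2\sqrt z)$ is positive up to its simple zero at $z=j_0^2/4$. So \eqref{eq:U} gives $J_0(2\sqrt{tU})\geqslant c_0\gamma$ for an absolute constant $c_0>0$. Moreover,
\[
\frac{l!\,(q+l)!}{q!}\geqslant\prod_{i=1}^li(n-i+1)\geqslant n^l .
\]
By Lemma \ref{lem:numerical}(iii), the second term of $\Psi$ thus has absolute value at most $e^4(4/(n\gamma))^l=O(1/(n\gamma))$. The same lemma and the inequality $1/(n\gamma)\leqslant\gamma/B^2$ now give
\[
\mathbb E\,\Psi\geqslant\gamma\big(c_0-O(B^{-2})-O(\gamma)\big)\geqslant0,
\]
provided that $B$ is large and $\gamma_0$ is small.

\smallskip
\emph{Step 4: the remaining subvarieties for $c=n$.} The following closed conditions hold on $C$, and hence on $S_a$: the point $v_0$ has the form $[v:wx]$; the vector $v-a_iwx$ lies on the line $v_i$; and $v_i=v_{i'}$ if $a_i=a_{i'}$. Thus $v-a_iwx$ defines a section of $\omega_0-\omega_i$ on $S_a$. If none of these sections vanishes identically on $Z$, Step 3 applies.

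Otherwise $v=a_{i_0}wx$ on $Z$ for some $i_0$, and $w$ has no zero on $Z$. Put $I=\{i\mid a_i=a_{i_0}\}$. On $Z$ we have $\omega_0=h$ and $\omega_i=h$ for $i\notin I$, while the $\omega_i$ with $i\in I$ coincide. If $\#I>n/2$, then $s\#I\geqslant\gamma$. So all $\beta-\gamma\omega_i$ are nef on $Z$, and Step 3 applies again.

If $\#I\leqslant n/2$, then
\[
\alpha|_Z=\frac2\gamma\,\xi+s\sum_{i\in I}\omega_i-t'h,\qquad t'=\gamma+s\#I\leqslant\frac12+\gamma,
\]
and $G_i|_Z=m_ih$ for $i\notin I$. Repeat Step 2 in $F\times(\P^N)^I$, with $t'$ in place of $t$ and $u_i=y_i/m_i$ for $i\notin I$. The bounds on $U$ are unchanged. For $b=n$ we now have
\[
(1+\gamma)t'U\leqslant\Big(\frac12+\gamma\Big)\frac{j_0^2}4<1=\Lambda_0 .
\]
So \eqref{eq:Psi} applies to every term, and \eqref{eq:goal} follows.
\end{proof}

\section{Optimality of the degrees}\label{se:optimal}

The next proposition gives the lower bound in Theorem \ref{B} for $c<2n$. For $c=2n$, that bound is less than $2$ by \eqref{eq:bessel}, and there is nothing to prove.

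\begin{prop}\label{prop:lower}
Let $0\leqslant k<n$. Let $D\subset\P^n$ be a simple normal crossing divisor with $c=n+k$ components, all of degree $m\geqslant2$. Suppose that $\Omega_{\P^n}(\log D)$ is almost ample. Then the largest zero of the Jacobi polynomial $P^{(k,k)}_{n-k}$ is at most $1-2/m$, and
\[
m\geqslant\frac{4n(n+1)}{j_k^2}-2 .
\]
\end{prop}

\begin{proof}
The class $\zeta$ is nef, since it is nef on each $\tilde D_I$. Hence
\[
Q(t):=\int_{Y_1(D)}\zeta^{c-1}\big(\zeta+(1-t)h\big)^{n-k}
\]
has non-negative coefficients as a polynomial in $1-t$. By \eqref{eq:logtangent}, $Y_1(D)$ is a complete intersection of $c$ divisors of class $\zeta+mh$ in $\P(\A^\vee\oplus\O^{c-1})$. In this bundle, $\zeta^{c-1}$ is the class of $\P(\A^\vee)=\P^n\times\P^n$, on which $\zeta=\omega-h$. With $d=m-1$, we get
\[
Q(t)=\int_{\P^n\times\P^n}(\omega-th)^{n-k}(\omega+dh)^{n+k}
=\sum_l\binom{n-k}l\binom{n+k}{n-l}(-t)^ld^{\,n-l}.
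\]
In particular $Q\neq0$, so $Q(t)>0$ for $t<1$. On the other hand, by \cite[(4.3.2)]{Sze},
\[
P^{(k,k)}_{n-k}(\cos\vartheta)=\cos^{2(n-k)}(\vartheta/2)\sum_l\binom n{k+l}\binom nl\big(-\tan^2(\vartheta/2)\big)^l .
\]
The last sum is a constant multiple of $Q(d\tan^2(\vartheta/2))$. Let $\cos\vartheta_1$ be the largest zero. By parity, we may take $0<\vartheta_1\leqslant\pi/2$. Then $d\tan^2(\vartheta_1/2)\geqslant1$, which means that $\cos\vartheta_1\leqslant1-2/m$. It follows that
\begin{equation}\label{eq:sin}
\sin^2\vartheta_1\geqslant\frac{4(m-1)}{m^2}\geqslant\frac4{m+2}.
\end{equation}

The function $\sin^k\vartheta\,P^{(k,k)}_{n-k}(\cos\vartheta)\,e^{\mathrm ik\phi}$ is a spherical harmonic of degree $n$ on the unit sphere. Its radial part is positive for $0<\vartheta<\vartheta_1$. So $n(n+1)$ is the lowest Dirichlet eigenvalue of the cap $\vartheta\leqslant\vartheta_1$ among functions with angular dependence $e^{\mathrm ik\phi}$.

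The stereographic projection $r=2\tan(\vartheta/2)$ maps the cap to a disc of radius $r_1=2\tan(\vartheta_1/2)$. It preserves the Dirichlet integral, and the spherical area element is at least $\cos^4(\vartheta_1/2)$ times the flat one. The test function $J_k(j_kr/r_1)e^{\mathrm ik\phi}$ therefore gives
\[
n(n+1)\leqslant\frac{j_k^2}{r_1^2\cos^4(\vartheta_1/2)}=\frac{j_k^2}{\sin^2\vartheta_1}.
\]
Together with \eqref{eq:sin}, this proves the bound on $m$.
\end{proof}

\section{A bigness criterion for complete intersections}\label{se:tools}

We now prove the two statements of \S\ref{sse:families}. Nothing from Sections \ref{se:main} and \ref{se:optimal} is used.

\subsection{Differentiation along the parameters}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
\emph{Choice of $P$.} Take a point of $C$ which is generic over a countable field of definition of $C\to S$ containing $\kk(f)$. Let $z\in S$ be its image. Let $\mathscr Z\subset S\times\prod P(W_i)$ be the closure of $(z,[f])$ over $\kk$. It dominates both factors and contains the image of $C\times\{[f]\}$. By generic smoothness, its tangent space $\mathscr T$ at $(z,[f])$ surjects onto $T_zS$ and onto $\bigoplus W_i/\C f_i$. The subspace $T_0=\mathscr T\cap T_zS$ is non-zero, since it contains the tangent line to the curve. Thus $\mathscr T$ induces a surjection
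\[
\psi:\bigoplus_iW_i/\C f_i\longrightarrow T_zS/T_0 .
\]
Choose subspaces $U_i\subset W_i/\C f_i$ such that $\psi$ restricts to an isomorphism on $\bigoplus U_i$. Put $\rho_i=\dim U_i$. Then $\sum\rho_i<\dim S$.

We claim that all $\rho_i\geqslant1$. Differentiate the $i$-th incidence equation, which holds on $\mathscr Z$. This shows that the linear form $(g_1,\dots,g_c)\mapsto g_i(z)$ factors through $\psi$. The form is non-zero and vanishes on all summands but the $i$-th. Hence $U_i\neq0$.

Consider the triples $(z',[f'],P)$ with $(z',[f'])\in\mathscr Z$, $[f']\in P$ and $\dim P_i=\rho_i$. They form an irreducible variety. At the triple given by $z$, $f$ and the $U_i$, the map $(z',[f'],P)\mapsto(z',P)$ is a submersion. Indeed, its second component is a submersion because $\mathscr Z\to\prod P(W_i)$ is one, and the kernel of the differential of that component maps onto $T_zS$ by the choice of the $U_i$. The map is therefore dominant. Now choose $P$ containing $[f]$, and generic among such over $\kk(z,f)$. Then $P$ is generic over $\kk$, and $z$ is generic in $S$ over $\kk(P)$.

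\smallskip
\emph{A section of small order.} By hypothesis, some multiple $\nu(\alpha+\sum\kappa_i\eta_i)$ has a non-zero section $\sigma$ on $\X_P$. We may take $\sigma$ to be defined over $\overline{\kk(P)}$. Then it does not vanish identically on the fibre over $z$.

Put $W=\bigoplus W_i$ and $K=\bigoplus K_i$, and let $\hat P\subset W$ be the linear subspace lying over $P$. On $K_z\cap\hat P$, the section $\sigma$ is a non-zero polynomial of degree $\nu\sum\kappa_i$. So it vanishes at $f$ to order at most $\nu\sum\kappa_i$.

Let $\X\subset S\times W$ be the total space of $K$. Choose a dense affine open set $W^\circ\subset\prod(W_i\setminus\{0\})$, defined over $\kk$, over which $\X$ is flat with reduced fibres and the direct image of $\nu\alpha$ commutes with base change. It contains $f$, since $f$ is generic. We regard $\sigma$ as a section of $\nu\alpha$ on $\X|_{\hat P\cap W^\circ}$. By base change, it extends to a section $\tilde\sigma$ on $\X|_{W^\circ}$. The order of $\tilde\sigma|_{K_z}$ at $f$ is still at most $\nu\sum\kappa_i$.

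\smallskip
\emph{Differentiation.} The constant $f$ is a section of $K|_C$. Expand $\tilde\sigma$ in the fibres of $K|_C$ along this section. The first term which is not identically zero has some degree $q\leqslant\nu\sum\kappa_i$, and defines a non-zero morphism
\[
\Sym^q(K|_C)\longrightarrow\nu\alpha|_C .
\]
Hence $\nu\alpha\cdot C\geqslant q\,\mu(K|_C)$. Since $\mu(K|_C)=\min_i\mu(K_i|_C)\leqslant0$, the proposition follows.
\end{proof}

\subsection{Proof of the criterion}
The idea is that a multiple of $X$ is a limit of generic complete intersections of much higher degree. On these, the loss in Proposition \ref{prop:diff} is negligible.

\begin{proof}[Proof of Theorem \ref{thm:big}]
We use induction on $b=\dim\pi(S)$, with no restriction on $\dim S$. Together with the theorem we prove the following statement, under the same hypotheses on $S$, $\alpha$ and the $G_i$.

\begin{itemize}
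\item[(N)] Let $W_i$ generate $G_i$, and let $s>0$ be rational. For all large $R$, the class $\alpha+sh$ is nef on the zero scheme $X_R$ of a very general element of $\bigoplus\Sym^RW_i$.
\end{itemize}

If $b=0$, then $\alpha$ is ample and both statements are clear. Let $b>0$. Given $s$, fix an integer $s_0>s$ such that $\alpha+s_0h$ is ample.

\smallskip
\emph{Statement \textup{(N)} below $b$ implies the theorem for $b$.} We may assume that $r:=\dim X\geqslant1$. Take $W_i=H^0(S,G_i)$, and let $S_1$ be the inverse image of a general hyperplane. Property $(\ast)$ passes to the components of $S_1$. Apply (N) to them, with $s/2$ in place of $s$. For large $R$, it follows that $\alpha+sh$ is ample on $\Gamma:=X_R\cap S_1$. By Bertini's theorem, $X_R$ is reduced of pure dimension $r$, and $\Gamma$ is a Cartier divisor on it.

Consider the polynomial
\[
p(\tau)=(\alpha+\tau h)^r\cdot X_R=R^c\int_S(\alpha+\tau h)^rG_1\cdots G_c .
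\]
Its coefficients are non-negative, by $(\ast)$ with $y=0$ applied to intersections of general members of $|h|$. We have $p(s_0)>0$, because $G_1\cdots G_c\cdot[S]$ is a positive multiple of $[X]$. Hence $p(s)>0$.

For sufficiently divisible $\nu$, successive restrictions to $\Gamma$ give
\[
h^0\big(X_R,\nu(\alpha+sh)\big)\geqslant h^0\big(X_R,\nu(\alpha+s_0h)\big)-\sum_{\nu s<i\leqslant\nu s_0}h^0(\Gamma,\nu\alpha+ih).
\]
Each $\nu\alpha+ih$ is the sum of $\nu(\alpha+sh)$ and a nef class. So for large $\nu$, all the terms on the right are Euler characteristics, by Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}. By Riemann--Roch, the right hand side equals
\[
\frac{\nu^r}{r!}\Big(p(s_0)-\int_s^{s_0}p'(\tau)\,d\tau\Big)+O(\nu^{r-1})=\frac{p(s)}{r!}\,\nu^r+O(\nu^{r-1}).
\]

Now specialize the equations of $X_R$ along a line to $(g_1^R,\dots,g_c^R)$. The flat limit $X_0$ is supported on $X$. By semicontinuity, $h^0(X_0,\nu(\alpha+sh))$ grows at least like a positive multiple of $\nu^r$. The sheaf $\O_{X_0}$ has a finite filtration whose quotients are coherent sheaves on the reduced irreducible variety $X$, which has dimension $r$. Hence $(\alpha+sh)|_X$ is big.

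\smallskip
\emph{The theorem up to $b$ implies \textup{(N)} for $b$.} Put $\alpha'=\alpha+\frac s2h$, and write
\[
\alpha+sh=(1-\delta)\alpha'+\delta(\alpha+s_0h),\qquad0<\delta<1 .
\]
Choose a rational $\kappa>0$ such that $\delta(\alpha+s_0h)-c\kappa\sum G_i$ is nef. Let $\ep$ be as in $(\ast)$, and let $R>\dim S/(\kappa\ep)$. Take the equations of $X_R$ generic over a countable algebraically closed field of definition $\kk$ of the data.

Let $C$ be a curve in $X_R$, and let $S'\subset S$ be the closure of its image over $\kk$. Let $P_i\subset P(\Sym^RW_i)$ be generic, with $\rho_i\geqslant1$ and $\sum\rho_i<\dim S'$. For $Z\subset S'$, formula \eqref{eq:integrate} shows that
\[
\int_{Z\times\prod\P^{\rho_i'}}e^{\alpha+\kappa\sum\eta_i}\prod_i(RG_i+\eta_i+y_i)
\]
is a positive multiple of
\[
\int_Ze^\alpha\prod_i\Big(G_i+\frac{\rho_i'/\kappa+y_i}R\Big).
\]
By the choice of $R$, this is non-negative for small $y_i\geqslant0$. So $(\ast)$ holds on $S'\times P$, whose image in $\P^N$ has dimension at most $b$. By the theorem, $\alpha'+\kappa\sum\eta_i$ is big on the irreducible complete intersection $\X_P\subset S'\times P$.

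The kernel of $\Sym^RW_i\otimes\O\to RG_i$ is a quotient of $K_i\otimes\Sym^{R-1}W_i$. By \eqref{eq:koszul}, its slope on $C$ is at least $-G_i\cdot C$. Proposition \ref{prop:diff} gives
\[
\alpha'\cdot C\geqslant-c\kappa\sum_iG_i\cdot C .
\]
By the choice of $\kappa$, we conclude that $(\alpha+sh)\cdot C\geqslant0$. This proves (N) and completes the induction.
\end{proof}

\end{document}
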